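\documentclass[11pt,a4paper]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\LZ}{\Z[t^{\pm 1}]}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Wh}{\operatorname{Wh}}
\newcommand{\sm}{\setminus}

\begin{document}

\title{Characterisation of peripherally cyclic slice discs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D$ be a locally flat slice disc for a knot $K$, and suppose that the group of $K$ has cyclic image in the group of $D$. We prove that $D$ is ambiently isotopic rel.\ boundary to the connected sum of Freedman's disc for $K$ with a unique $2$-knot. The group of $D$ is arbitrary; in particular it need not be good. When this group is $\Z$, the result is the uniqueness theorem of Conway and Powell. The hypothesis is optimal: these are exactly the slice discs that are determined, modulo local knotting, by the kernel of the map from the knot group to the disc group. As an application, we remove the homotopy ribbon hypothesis from the classification of discs with group $\Z\ltimes\Z[\frac12]$.
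\end{abstract}

\maketitle

\section{Introduction}

Let $K\subset S^3$ be an oriented knot with exterior $X_K$, and let $D\subset D^4$ be a locally flat slice disc for $K$ with exterior $N_D$. We write $\pi(K):=\pi_1(X_K)$ and $\pi(D):=\pi_1(N_D)$ for their groups, and $\iota_D\colon\pi(K)\to\pi(D)$ for the map induced by inclusion. The disc is \emph{homotopy ribbon} if $\iota_D$ is onto. This paper concerns the classification of slice discs up to topological ambient isotopy rel.\ boundary.

Our starting point is the following theorem of Conway and Powell \cite[Theorems 1.5 and 1.6]{CP}. Its existence statements are due to Freedman \cite[Theorem 11.7B]{FQ} and to Friedl and Teichner \cite{FrT}. Throughout, $G$ denotes the Baumslag-Solitar group $\Z\ltimes\Z[\frac12]$.

\begin{theorem}[Conway-Powell]\label{thm:CP}
Let $K$ be an oriented knot, and consider its slice discs up to ambient isotopy rel.\ boundary.
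\begin{enumerate}
\item There is a slice disc with group $\Z$ if and only if $\Delta_K\doteq1$, and this disc $D_K$ is unique.
\item The homotopy ribbon discs with group $G$ correspond bijectively to the lagrangians of the Blanchfield pairing that determine a map onto $G$ satisfying the Friedl-Teichner Ext condition and are isomorphic to $\LZ/(t-2)$ or $\LZ/(2t-1)$. There are at most two.
\end{enumerate}
\end{theorem}

The proof applies the $5$-dimensional $s$-cobordism theorem to the disc exteriors, so it needs $\pi(D)$ to be good in the sense of Freedman. Conway \cite{Con} extended the method to aspherical homotopy ribbon discs with certain other $2$-dimensional groups, but its conclusion is only an $s$-cobordism unless the group is good. This is a serious restriction. Krushkal \cite{Kru} has shown that amenable groups are good, whereas the preprint \cite{OAI} announces that no group containing a nonabelian free group is. (We use neither result.)

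We shall give a classification that holds for every disc group. The hypothesis on $\pi(D)$ is replaced by one on the image of the knot group.

\begin{definition}
The \emph{peripheral image} of a slice disc $D$ is the image of $\iota_D$. We call $D$ \emph{peripherally cyclic} if this image is cyclic, that is if $\ker\iota_D$ is the commutator subgroup of $\pi(K)$.
\end{definition}

\subsection{Peripherally cyclic discs}

For every $2$-knot $S$, the disc $D_K\#S$ is peripherally cyclic, and its group is that of $S$. Our main result says that there are no other examples and no repetitions.

\begin{theorem}\label{thm:Main}
An oriented knot $K$ bounds a peripherally cyclic slice disc if and only if $\Delta_K\doteq1$. In this case $S\mapsto D_K\#S$ is a group preserving bijection between
\begin{itemize}
\item oriented $2$-knots in $S^4$, up to equivalence;
\item peripherally cyclic slice discs for $K$, up to ambient isotopy rel.\ boundary.
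\end{itemize}
Its inverse is $D\mapsto D\cup_K-D_K$.
\end{theorem}

A $2$-knot with group $\Z$ is trivial \cite[Theorem 11.7A]{FQ}, so the uniqueness in Theorem~\ref{thm:CP}~(1) is the case $\pi(D)=\Z$. For many other groups the peripheral condition is also automatic, and we obtain a classification of the discs with a fixed group.

\begin{corollary}\label{cor:Fixed}
Suppose that $\Delta_K\doteq1$, and let $\pi$ be a group with no nontrivial perfect subgroup, for example a residually solvable group. Then the slice discs for $K$ with group $\pi$, up to ambient isotopy rel.\ boundary, are in bijection with the $2$-knots with group $\pi$.
\end{corollary}

Theorem~\ref{thm:Main} extends to satellites, to surfaces of any genus and to other $4$-manifolds. Given a link $R$ in the interior of $S^1\times D^2$ and a knot $J$, let $R(J)\subset S^3$ be the untwisted satellite. Its exterior contains $X_J$. We write $O$ for the unknot.

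\begin{theorem}\label{thm:Satellite}
Let $X$ be a connected $4$-manifold with boundary $S^3$, and suppose that $\Delta_J\doteq1$. Consider properly embedded surfaces in $X$ up to homeomorphisms of $X$ rel.\ boundary. There is a bijection between
\begin{itemize}
\item surfaces with boundary $R(O)$;
\item surfaces $\Sigma$ with boundary $R(J)$ such that $\pi_1(X_J)$ has cyclic image in $\pi_1(X\sm\Sigma)$.
\end{itemize}
It preserves the homeomorphism type of the surface, the group of its complement, and the image of the link group in that group.
\end{theorem}

Both theorems come from the next result, in which $\pi_1(N)$ is unrestricted.

\begin{theorem}\label{thm:Absorb}
Let $N$ be a connected $4$-manifold, let $Y\subset\partial N$ be a connected $3$-dimensional submanifold, and let $Y\times I\subset N$ be the part of a boundary collar that lies over $Y$. Let $Q$ be a connected $5$-manifold with $\partial Q=(Y\times I)\cup_\partial E$, where $E$ is connected, and set $\Gamma:=\pi_1(Q)$. Assume that
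\begin{enumerate}
\item $\Gamma$ has subexponential growth and $\Wh(\Gamma)=0$;
\item $\pi_1(E)\to\Gamma$ is an isomorphism and $H_*(Q,Y;\Z[\Gamma])=0$;
\item $A:=\ker(\pi_1(Y)\to\Gamma)$ maps trivially to $\pi_1(N)$.
\end{enumerate}
Then the manifold obtained from $N$ by replacing $Y\times I$ with $E$ is homeomorphic to $N$ rel.\ boundary.
\end{theorem}

It is easy to see that the two manifolds are $s$-cobordant. The difficulty is to trivialise the $s$-cobordism when $\pi_1(N)$ is not good. We do this in three steps.
\begin{enumerate}
\item The group $A$ is perfect. In Proposition~\ref{prop:Neighbourhood} we use this to find a neighbourhood $U$ of $Y$ in which $A$ already dies, but whose fundamental group has the same image in $\pi_1(N)$ as $\pi_1(Y)$.
\item Since $A$ dies in $\pi_1(U)$, the $s$-cobordism can be built over $U$.
\item In Proposition~\ref{prop:sCob} we show that an $s$-cobordism over $U$ becomes a product over $N$ as soon as the image of $\pi_1(U)$ in $\pi_1(N)$ is good.
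\end{enumerate}
The first step is the main one. It adapts an idea of Freedman and Teichner \cite{FT}, who played the nilpotence of Milnor groups against the growth of the ambient fundamental group. Here perfectness of $A$ allows us to use the growth of $\Gamma$ instead. The third step rests on a form of the disc embedding theorem recorded by Cha and Powell \cite{ChP}.

\subsection{Characterisation of peripherally cyclic discs}

Two slice discs $D$ and $D'$ for $K$ \emph{agree modulo local knotting} if $D\#S$ and $D'\#S'$ are ambiently isotopic rel.\ boundary for some $2$-knots $S$ and $S'$. Miller and Powell \cite[Proposition 6.1]{MP} observed that this forces $\ker\iota_D=\ker\iota_{D'}$. Meier and Miller \cite[Section 1.1]{MM} asked whether the kernel is a complete invariant in the topological category. We answer this for each kernel separately.

\begin{theorem}\label{thm:Char}
For a slice disc $D$ for $K$, the following are equivalent.
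\begin{enumerate}
\item The disc $D$ is peripherally cyclic.
\item Every slice disc for $K$ with the same kernel as $D$ agrees with $D$ modulo local knotting.
\item Modulo local knotting, only finitely many slice discs for $K$ have the same kernel as $D$.
\end{enumerate}
\end{theorem}

Thus the analogue of Theorem~\ref{thm:Main} is false for every other peripheral image, including $G$.

\subsection{Slice discs with group $\Z\ltimes\Z[\frac12]$}

Theorem~\ref{thm:Main} also supplies the discs that are missing from Theorem~\ref{thm:CP}~(2). Let $F$ be the $2$-knot known as Fox's Example 10, whose group is $G$, and let $F^r$ be its reverse.

\begin{theorem}\label{thm:G}
Up to ambient isotopy rel.\ boundary, every oriented knot $K$ has at most two slice discs with group $G$.
\begin{enumerate}
\item If $\Delta_K\doteq1$ there are exactly two, namely $D_K\#F$ and $D_K\#F^r$.
\item Otherwise all of them are homotopy ribbon, and so are listed by Theorem~\ref{thm:CP}~(2).
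\end{enumerate}
\end{theorem}

Let us say what is not achieved. Theorem~\ref{thm:Main} reduces a classification of discs to that of $2$-knots, which we do not address. We do not classify the discs with peripheral image $G$ and arbitrary group. Finally, Theorem~\ref{thm:Char} shows that a slice knot has either one or infinitely many slice discs modulo local knotting, and we do not know whether the first case occurs for a nontrivial knot.

\subsection*{Organisation}
Section~\ref{sec:Nbhd} constructs the neighbourhood $U$, and Section~\ref{sec:sCob} proves Theorem~\ref{thm:Absorb}. Theorems~\ref{thm:Main} and~\ref{thm:Satellite} are deduced in Section~\ref{sec:Main}. Sections~\ref{sec:Char} and~\ref{sec:G} contain the proofs of Theorems~\ref{thm:Char} and~\ref{thm:G}. Section~\ref{sec:Examples} gives examples, and Section~\ref{sec:Relax} treats isotopies that move the boundary.

\subsection*{Conventions.}
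Manifolds are topological, compact and oriented unless they arise as complements, except that the surfaces in Theorem~\ref{thm:Satellite} need not be oriented. Submanifolds are locally flat, and $I=[0,1]$. Two $2$-knots are equivalent if they are related by a homeomorphism of pairs that preserves both orientations. By the Alexander trick, two surfaces in $D^4$ are ambiently isotopic rel.\ boundary if and only if they are related by a homeomorphism rel.\ boundary.

Good groups are defined by the $\pi_1$-null disc property \cite[Definition 12.12]{DET}. We only need that groups of subexponential growth are good \cite{FT,KQ}, and that subgroups of good groups are good.

\section{Neighbourhoods that kill a perfect subgroup.}\label{sec:Nbhd}

The aim of this section is to prove the following proposition.

\begin{proposition}\label{prop:Neighbourhood}
Let $N$ be a connected $4$-manifold and let $Y\subset\partial N$ be a connected $3$-dimensional submanifold. Let $\pi_1(Y)\to\Gamma$ be an epimorphism onto a finitely presented group of subexponential growth, whose kernel $A$ is perfect and maps trivially to $\pi_1(N)$. Then there is a connected codimension zero submanifold $U\subset N$, which is a neighbourhood of $Y$, such that
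\begin{enumerate}
\item $A$ maps trivially to $\pi_1(U)$;
\item $\pi_1(U)$ and $\pi_1(Y)$ have the same image in $\pi_1(N)$.
\end{enumerate}
\end{proposition}

\subsection{A nilpotence lemma.}
We begin with the group theory. By Fitting's theorem, a product of $k$ abelian normal subgroups of a group is nilpotent of class at most $k$.

\begin{lemma}\label{lem:Nilpotent}
Let $1\to\Pi_0\to\Pi\to\Gamma\to1$ be an exact sequence of groups, where $\Gamma$ has subexponential growth. Suppose that $\Pi_0$ is generated by the $\Pi$-conjugates of abelian subgroups $M_1,\dots,M_n$, each of which is normal in $\Pi_0$. Let $L\le\Pi$ be a finitely generated subgroup that maps onto $\Gamma$. If $A\le L\cap\Pi_0$ is perfect and is the normal closure in $L$ of a finite set, then $A$ is trivial.
\end{lemma}

\begin{proof}
Fix a finite generating set of $L$, and use it to measure word length in both $L$ and $\Gamma$. Let $\beta(s)$ be the number of elements of $\Gamma$ of length at most $s$. Let $\gamma_1,\dots,\gamma_r$ normally generate $A$ in $L$, and define
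\begin{align*}
A_s&:=\langle w\gamma_kw^{-1}\mid w\in L,\ |w|\le s,\ 1\le k\le r\rangle,\\
V_s&:=\langle wM_iw^{-1}\mid w\in L,\ |w|\le s,\ 1\le i\le n\rangle.
\end{align*}
The group $wM_iw^{-1}$ is an abelian normal subgroup of $\Pi_0$, and it depends only on $i$ and the image of $w$ in $\Gamma$. Hence $V_s$ is nilpotent of class at most $n\beta(s)$. Since $L$ maps onto $\Gamma$, the $V_s$ exhaust $\Pi_0$.

The $A_s$ exhaust $A$, and since $A$ is perfect, so do the subgroups $[A_s,A_s]$. As $A_0$ is finitely generated, there is an $\ell\ge1$ with $A_0\subset[A_\ell,A_\ell]$ and $A_0\subset V_\ell$. Conjugating by words of length at most $s$ gives
\[
A_s\subset[A_{s+\ell},A_{s+\ell}]\qquad\text{and}\qquad A_s\subset V_{s+\ell}.
\]
Writing $(h)$ for the $h$th derived subgroup, we obtain by induction
\[
A_0\subset(A_{h\ell})^{(h)}\subset(V_{(h+1)\ell})^{(h)}\qquad\text{for all }h\geq 0.
\]
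The $h$th derived subgroup of a group lies in the $2^h$th term of its lower central series. The group on the right is therefore trivial once $2^h>n\beta((h+1)\ell)$, and this holds for large $h$ because $\beta$ is subexponential. So $A_0$ is trivial, and hence so is $A$.
\end{proof}

\subsection{The construction of the neighbourhood.}
A neighbourhood of $Y$ together with null-homotopies for normal generators of $A$ satisfies (1). It may fail (2) because of the double points of the null-homotopies. At each double point we shall use finger moves to modify one sheet, until the null-homotopies can be chosen to avoid it.

\begin{proof}[Proof of Proposition~\ref{prop:Neighbourhood}]
The complement of an interior point of $N$ has a smooth structure in which $Y$ is a smooth submanifold \cite[Theorem 8.2]{FQ}. We work smoothly in this complement.

\smallskip
\emph{Step 1: thickening the null-homotopies.}
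As $\Gamma$ is finitely presented, $A$ is normally generated by finitely many elements $\gamma_1,\dots,\gamma_r$. Take a collar $Y\times I$ with $Y=Y\times\{0\}$, and represent the $\gamma_k$ by a link in $Y\times\{1\}$. Its components bound generically immersed discs with interiors outside the collar. Thickening these discs gives a $4$-manifold
\[
P=(Y\times I)\cup(r\text{ two-handles}),\qquad\pi_1(P)=\Gamma,
\]
and an immersion $j\colon P\to N$ that extends the inclusion of the collar. The image of $j_*$ equals the image $H$ of $\pi_1(Y)$ in $\pi_1(N)$.

Number the double points, including intersections between different discs, from $1$ to $n$. The $i$th double point determines two boxes $B_i,B_i'\subset P$, each of the form
\[
(\text{a small disc in the core of a handle})\times D^2\cong D^2\times D^2.
\]
These $2n$ boxes are disjoint. The map $j$ identifies $(u,v)\in B_i$ with $(v,u)\in B_i'$, and makes no other identifications. Set
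\[
c_i:=\{0\}\times D^2\subset B_i\qquad\text{and}\qquad d_i:=D^2\times\{0\}\subset B_i'.
\]
Thus $c_i$ is a properly embedded disc in $P$, parallel to a cocore, and $j$ maps the parametrised discs $c_i$ and $d_i$ to $N$ in the same way.

\smallskip
\emph{Step 2: finger moves.}
Let $\Pi:=\pi_1(P\sm\bigcup_ic_i)$. The kernel $\Pi_0$ of $\Pi\to\pi_1(P)=\Gamma$ is normally generated by meridians $m_i$ of the $c_i$. Let $\overline\Pi$ be the quotient of $\Pi$ by the relations
\begin{equation}\label{eq:Finger}
[m_i,wm_iw^{-1}]=1\qquad(1\le i\le n,\ w\in\Pi_0),
\end{equation}
and let $\overline\Pi_0$ be the image of $\Pi_0$. The normal closure $M_i$ of $m_i$ in $\overline\Pi_0$ is abelian, and the $\overline\Pi$-conjugates of the $M_i$ generate $\overline\Pi_0$. Apply Lemma~\ref{lem:Nilpotent} to $\overline\Pi$ and the images of $\pi_1(Y)$ and $A$. It shows that the $\gamma_k$ are trivial in $\overline\Pi$. They are therefore killed by finitely many of the relations \eqref{eq:Finger}.

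A finger move of $c_i$ with itself, along an arc representing $w$, changes the fundamental group of the complement by adding the relation $[m_i,wm_iw^{-1}]=1$ \cite[Lecture I]{Cas}. Perform one such move for each of our finitely many relations. By general position the guiding arcs are disjoint and miss the cocores $\{0\}\times D^2\subset B_k'$, so we may assume that they miss all the boxes $B_k'$. We obtain immersions $e_i\colon D^2\to P$, which agree with $c_i$ near the boundary, such that
\begin{enumerate}
\item[(a)] the images $C_i:=e_i(D^2)$ are pairwise disjoint and miss $Y\cup\bigcup_kB_k'$;
\item[(b)] every loop in $C_i$ is null-homotopic in $P$;
\item[(c)] $A$ maps trivially to $\pi_1(P\sm C)$, where $C:=\bigcup_iC_i$.
\end{enumerate}
Property (b) holds because each $w$ that we used lies in $\Pi_0$.

\smallskip
\emph{Step 3: regluing.}
Let $P_0$ be the closure of $P\sm\bigcup_iB_i'$. Then $P$ is obtained from $P_0$ by attaching the $B_i'$ as $2$-handles with cores $d_i$. The only identifications that $j$ makes on $P_0$ are between the solid tori
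\[
T_i:=D^2\times S^1\subset B_i\cap\partial P\qquad\text{and}\qquad T_i':=S^1\times D^2\subset B_i'.
\]
Let $\nu$ be an open regular neighbourhood of $C\cup\bigcup_iT_i$ in $P$ whose closure misses $Y\cup\bigcup_iB_i'$. Set
\[
P_1:=P_0\sm\nu\qquad\text{and}\qquad P_2:=P_1\cup d_1\cup\dots\cup d_n.
\]
The space $P_2$ is a deformation retract of $P\sm\nu$. The inclusion $P\sm\nu\subset P\sm C$ is a homotopy equivalence, since the $T_i$ lie in $\partial P$. Hence $P_2$ is connected and, by (c), $A$ maps trivially to $\pi_1(P_2)$. As $P_2$ is obtained from $P_1$ by attaching $2$-cells, $P_1$ is connected and $\pi_1(P_1)\to\pi_1(P_2)$ is onto.

Define $f\colon P_2\to N$ to be $j$ on $P_1$, and $j\circ e_i$ on $d_i=D^2$. This is continuous because $j\circ e_i$ agrees with $j|_{d_i}$ on $\partial d_i$. The map $j$ is injective on $P_1$, since $P_1$ misses the $T_i$. The images under $e_i$ of the interior of $D^2$ lie in $P_0$, are pairwise disjoint, and miss $P_1$ and all the $T_k$ and $T_k'$. So the only failure of injectivity of $f$ comes from the finitely many double points of the individual maps $e_i$.

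It follows that $\pi_1(f(P_2))$ is generated by the image of $\pi_1(P_1)$ together with conjugates of loops in the $j(C_i)$. The former maps into $j_*\pi_1(P)=H$, and the latter are null-homotopic in $N$ by (b). Since $Y\subset f(P_2)$, the image of $\pi_1(f(P_2))$ in $\pi_1(N)$ is exactly $H$. Moreover $A$ dies in $\pi_1(f(P_2))$, because it dies in $\pi_1(P_2)$. A regular neighbourhood $U$ of $f(P_2)$ in $N$ therefore has both required properties.
\end{proof}

\section{Trivialising the $s$-cobordism.}\label{sec:sCob}

The group $\pi_1(U)$ that we have produced need not be good; only its image in $\pi_1(N)$ is. In this section we explain why that is enough, and then prove Theorem~\ref{thm:Absorb}.

\subsection{Disc embedding and $s$-cobordisms with good image.}

\begin{lemma}\label{lem:DET}
Let $M_0\subset M$ be connected $4$-manifolds such that the image of $\pi_1(M_0)$ in $\pi_1(M)$ is good. Let $f_1,\dots,f_k$ be generically immersed discs in $M_0$ with disjointly embedded boundaries in $\partial M_0\cap\partial M$. Suppose that there are framed immersed spheres $g_1,\dots,g_k$ in $M_0$ whose intersection and self-intersection numbers, computed over $\Z[\pi_1(M_0)]$, satisfy
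\[
\lambda(f_i,g_j)=\delta_{ij},\qquad\lambda(g_i,g_j)=0,\qquad\mu(g_i)=0.
\]
Then the framed boundaries of the $f_i$ bound disjoint locally flat framed discs in $M$.
\end{lemma}

\begin{proof}
The first stage of the proof of the disc embedding theorem makes no assumption on the fundamental group; see \cite[pp.~86--87]{FQ} and the remark closing \cite[Section 1.2]{PRT}. Carry it out in $M_0$. It replaces the $f_i$ with a properly immersed union-of-discs-like capped grope $\mathcal G\subset M_0$ of height two, with the same framed boundary, whose bottom stage $\mathcal G_1$ has geometrically dual spheres.

By \cite[Theorem 3.4]{ChP}, the framed boundary of a properly immersed capped grope of height at least $1.5$ bounds disjoint flat discs in $M$, provided that
\[
\pi_1(\nu\mathcal G\sm\mathcal G_1)\longrightarrow\pi_1(M\sm\mathcal G_1)
\]
has good image for every choice of basepoint. The dual spheres show that $\pi_1(M\sm\mathcal G_1)\to\pi_1(M)$ is an isomorphism. Since $\nu\mathcal G\subset M_0$, the image in question is isomorphic to a subgroup of the image of $\pi_1(M_0)$, and so is good.
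\end{proof}

\begin{proposition}\label{prop:sCob}
Let $U$ be a connected codimension zero submanifold of a connected $4$-manifold $N$, such that the image of $\pi_1(U)$ in $\pi_1(N)$ is good. If $(W;U,U')$ is an $s$-cobordism rel.\ boundary, then $\overline{N\sm U}\cup U'$ is homeomorphic to $N$ rel.\ boundary.
\end{proposition}

\begin{proof}
Apply to $W$ the proof of the $s$-cobordism theorem, up to the point at which the disc embedding theorem is invoked; see \cite[Section 7.1]{FQ} or \cite[Chapter 20]{DET}. This part of the proof is valid for every fundamental group. It yields a handle decomposition of $W$ relative to $U$ with only $2$- and $3$-handles, and the following data in the middle level $U_{1/2}$, whose fundamental group is $\pi_1(U)$.
\begin{itemize}
\item The belt spheres $a_i$ of the $2$-handles and the attaching spheres $b_i$ of the $3$-handles satisfy $\lambda(a_i,b_j)=\delta_{ij}$.
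\item The exterior $M_0$ of $\bigcup_i(a_i\cup b_i)$ in $U_{1/2}$ contains null-homotopies for the meridians of all these spheres.
\item The excess intersections between the $a_i$ and the $b_j$ are paired by framed immersed Whitney discs in $M_0$. These have framed algebraically dual spheres in $M_0$, obtained from Clifford tori, on which $\lambda$ and $\mu$ vanish.
\end{itemize}

Now extend $W$ by a product to the cobordism $W^+:=W\cup(\overline{N\sm U}\times I)$ from $N$ to $\overline{N\sm U}\cup U'$. It has the same handles as $W$. The exterior of the spheres in its middle level is $M:=M_0\cup\overline{N\sm U}$. By the second item, $\pi_1(M_0)\to\pi_1(M)$ is identified with $\pi_1(U)\to\pi_1(N)$, so it has good image.

Lemma~\ref{lem:DET} gives disjointly embedded framed Whitney discs in $M$. After the corresponding Whitney moves, $a_i$ meets $b_i$ in one point and misses the other $b_j$. All the handles of $W^+$ then cancel, so $W^+$ is a product rel.\ boundary.
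\end{proof}

\subsection{The proof of Theorem~\ref{thm:Absorb}.}

\begin{proof}[Proof of Theorem~\ref{thm:Absorb}]
By assumption (2), $H_0(Y;\Z[\Gamma])=\Z$ and $H_1(Y;\Z[\Gamma])=0$. So $\pi_1(Y)\to\Gamma$ is onto and its kernel $A$ is perfect. The group $\Gamma$ is finitely presented because $Q$ is compact. Let $U$ be given by Proposition~\ref{prop:Neighbourhood}. Shortening the collar does not affect the statement, so we may assume that $U$ is a neighbourhood of $Y\times I$.

Let $U_1$ be the closure of $U\sm(Y\times I)$. It is a deformation retract of $U$, and it meets $Y\times I$ in $(Y\times\{1\})\cup(\partial Y\times I)\simeq Y$. Set
\[
U':=U_1\cup E\qquad\text{and}\qquad W:=(U\times[0,1])\cup_{(Y\times I)\times\{1\}}Q.
\]
Then $W$ is a cobordism rel.\ boundary from $U$ to $U'$. We claim that it is an $s$-cobordism.

By the Seifert-van Kampen theorem, $\pi_1(W)$ is the quotient of $\pi:=\pi_1(U)$ by the normal closure of the image of $A$. This image is trivial, so $\pi\to\pi_1(W)$ is an isomorphism. Since $\pi_1(U_1)\cong\pi$ and $\pi_1(E)\cong\Gamma$, the same theorem shows that $\pi_1(U')\to\pi_1(W)$ is an isomorphism.

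A handle decomposition of $Q$ relative to $Y\times I$ \cite[Theorem 9.1]{FQ} gives an identification of based chain complexes
\[
C_*(W,U;\Z[\pi])=\Z[\pi]\otimes_{\Z[\Gamma]}C_*(Q,Y\times I;\Z[\Gamma]).
\]
The complex $C_*(Q,Y\times I;\Z[\Gamma])$ is contractible by (2), and its torsion lies in $\Wh(\Gamma)=0$. So $U\to W$ is a simple homotopy equivalence. By Poincar\'e duality $H_*(W,U';\Z[\pi])=0$ as well, which proves the claim.

The image of $\pi_1(U)$ in $\pi_1(N)$ equals that of $\pi_1(Y)$, which is a quotient of $\Gamma$ by (3). It therefore has subexponential growth and is good. Proposition~\ref{prop:sCob} completes the proof.
\end{proof}

\section{The proofs of Theorems~\ref{thm:Main} and~\ref{thm:Satellite}.}\label{sec:Main}

Suppose that $\Delta_J\doteq1$, and fix a slice disc $D_J$ with group $\Z$. Removing a standard ball pair from the interior of $(D^4,D_J)$ leaves a concordance $C\subset S^3\times I$ from $J$ to $O$. Let $Z$ be its exterior, so that
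\[
S^3\times I=Z\cup(S^1\times D^2\times I)\qquad\text{and}\qquad\partial Z=X_J\cup(T^2\times I)\cup X_O.
\]
Here we use the framing of $C$ that comes from $D_J$, which restricts to the zero framing at both ends. The exterior of $D_J$ is a homotopy circle \cite[Lemma 2.1]{CP}. It is obtained from $Z$ by attaching $S^1\times D^3$ along $X_O$, and $X_O\subset S^1\times D^3$ is a homotopy equivalence. Hence $Z$ is a homotopy circle, with fundamental group generated by a meridian.

The submanifold $R(C):=R\times I\subset S^1\times D^2\times I$ is a concordance from $R(J)$ to $R(O)$. We write $-R(C)$ for its reflection in the $I$ coordinate.

\begin{proof}[Proof of Theorem~\ref{thm:Satellite}]
Attaching $(S^3\times I,R(C))$ to $X$ as an external collar turns a surface with boundary $R(O)$ into one with boundary $R(J)$. Call this operation $\Phi$. Let $\Psi$ be the operation in the other direction given by attaching $-R(C)$. Both are well defined on equivalence classes. In the complement of $\Phi(\Sigma)$, the map from $\pi_1(X_J)$ factors through $\pi_1(Z)=\Z$, so it has cyclic image.

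We show that $\Phi\Psi(\Sigma)$ is equivalent to $\Sigma$ whenever $\pi_1(X_J)$ has cyclic image in $\pi_1(X\sm\Sigma)$. Arrange that $\Sigma$ is a product near $\partial X$, and let $N$ be the exterior of a thin tubular neighbourhood of $\Sigma$. Then $Y:=X_J$ lies in $\partial N$. The pair $(X,\Phi\Psi(\Sigma))$ is obtained from $(X,\Sigma)$ by replacing the collar $Y\times I\subset N$ with
\[
E:=Z\cup_{X_O}-Z.
\]
Set $Q:=Z\times I$. The closure of the complement of $X_J\times I$ in $\partial Q$ is
\[
(Z\times\{0\})\cup(X_O\times I)\cup(Z\times\{1\})\cup(T^2\times I\times I).
\]
The last piece is attached along the product of $T^2$ with three sides of the square, so it is a collar. This identifies $\partial Q$ with $(Y\times I)\cup_\partial E$.

We check the hypotheses of Theorem~\ref{thm:Absorb}. We have $\Gamma=\Z$, which gives (1). By the Seifert-van Kampen theorem, $\pi_1(E)\to\Gamma$ is an isomorphism. The infinite cyclic cover of $Q$ is contractible, and that of $X_J$ is acyclic because $\Delta_J\doteq1$. This gives (2). Condition (3) says that the commutator subgroup of $\pi_1(X_J)$ dies in $\pi_1(N)$, which is our assumption. The theorem provides a homeomorphism rel.\ boundary between the two exteriors. Extending it by the identity over the tubular neighbourhood shows that $\Phi\Psi(\Sigma)$ is equivalent to $\Sigma$.

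The same argument shows that $\Psi\Phi$ is the identity. This time take $Y=X_O$ and $E=-Z\cup_{X_J}Z$, with the same $Q$. Again $\pi_1(E)=\Z$, since $\pi_1(X_J)\to\pi_1(Z)$ is onto, and now $A$ is trivial.

Finally, since $X_O\to Z$ is a homotopy equivalence, so is the inclusion of the exterior of $\Sigma$ in that of $\Phi(\Sigma)$. In the common fundamental group, the images of the two link groups both equal the image of $\pi_1((S^1\times D^2)\sm R)$, because $\pi_1(T^2)\to\pi_1(Z)$ is onto.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
Suppose that $D$ is peripherally cyclic. Then
\[
H_1(X_K;\Q[t^{\pm1}])\longrightarrow H_1(N_D;\Q[t^{\pm1}])
\]
is the zero map. Its kernel is a lagrangian of the nonsingular rational Blanchfield pairing \cite[Theorem 4.4]{COT}. So the rational Alexander module vanishes, and $\Delta_K\doteq1$. Conversely, if $\Delta_K\doteq1$ then $D_K$ is peripherally cyclic.

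Removing and replacing a standard ball pair identifies $2$-knots with slice discs for $O$, up to ambient isotopy rel.\ boundary. This is the fact that makes connected sums well defined; in the topological category it follows from the uniqueness of normal bundles \cite[Section 9.3]{FQ}, see also \cite{Liv}. Now apply Theorem~\ref{thm:Satellite} with $X=D^4$, with $J=K$, and with $R$ the core of the solid torus. Under the identification above, $\Phi(S)=D_K\#S$ and $\Psi(D)=D\cup_K-D_K$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Fixed}]
The commutator subgroup of $\pi(K)$ is perfect, so it has trivial image in $\pi$. Every slice disc with group $\pi$ is therefore peripherally cyclic, and Theorem~\ref{thm:Main} applies.
\end{proof}

\section{Characterising peripherally cyclic discs.}\label{sec:Char}

In this section we prove Theorem~\ref{thm:Char}. We modify a disc by the usual satellite construction along a curve in its complement, and detect the change with a von Neumann dimension.

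Let $\Sigma$ be a slice disc or a $2$-knot, let $\eta$ be an element of its group $\pi(\Sigma)$, and let $T$ be a $2$-knot with meridian $m$. Represent $\eta$ by a smooth circle in the interior of the complement of $\Sigma$. This circle is unknotted in $D^4$ or $S^4$. So it has a neighbourhood $S^1\times D^3$, disjoint from $\Sigma$, whose complement is the connected sum of the ambient manifold with $D^2\times S^2$. Replace this neighbourhood with the exterior of $T$. The ambient manifold is unchanged rel.\ boundary, and $\Sigma$ becomes a new disc or $2$-knot $\Sigma(\eta,T)$. Its group is the pushout
\begin{equation}\label{eq:Pushout}
\pi(\Sigma(\eta,T))=\big(\pi(\Sigma)*\pi(T)\big)/\langle\!\langle\eta m^{-1}\rangle\!\rangle.
\end{equation}
Abelianising $\pi(T)$ retracts this group onto $\pi(\Sigma)$. In particular, for a slice disc $D$, the discs $D$ and $D(\eta,T)$ have the same kernel. The group of $D\#T$ is also given by \eqref{eq:Pushout}, with $\eta$ a meridian.

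Fix a countable group $\Omega$. Given a finitely generated group $\pi$ and a homomorphism $\sigma\colon\pi\to\Omega$, a \emph{$\sigma$-cocycle} is a map $c\colon\pi\to\ell^2\Omega$ such that $c(gh)=c(g)+\sigma(g)c(h)$. Equivalently, $(c,\sigma)$ is a homomorphism $\pi\to\ell^2\Omega\rtimes\Omega$. Evaluating on $k$ generators identifies the $\sigma$-cocycles that vanish on a given subgroup with a closed subspace of $(\ell^2\Omega)^k$ that is invariant under the right $\Omega$-action. Its von Neumann dimension lies in $[0,k]$, does not depend on the generators, and is zero only for the zero space \cite[Section 1.1]{Lue}.

For a slice disc $D$ for $K$ and a homomorphism $\rho\colon\pi(K)\to\Omega$ that extends over $\pi(D)$, define
\[
b_D(\rho):=\sup_{\sigma\circ\iota_D=\rho}\dim_\Omega\{\sigma\text{-cocycles on }\pi(D)\text{ that vanish on }\operatorname{im}\iota_D\}.
\]
Similarly, for a $2$-knot $T$ with meridian $m$, and for $\omega\in\Omega$, define
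\[
b_T(\omega):=\sup_{\sigma(m)=\omega}\dim_\Omega\{\sigma\text{-cocycles on }\pi(T)\text{ that vanish on }m\}.
\]
Both suprema are finite. Since $m$ normally generates $\pi(T)$, we have $b_T(1)=0$.

\begin{lemma}\label{lem:Additive}
Let $\mu\in\pi(K)$ be a meridian and let $\eta\in\pi(K)$. Then
\[
b_{D(\iota_D(\eta),T)}(\rho)=b_D(\rho)+b_T(\rho(\eta))\qquad\text{and}\qquad b_{D\#T}(\rho)=b_D(\rho)+b_T(\rho(\mu)).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:Pushout}, an extension of $\rho$ over the new group is a pair $(\sigma_1,\sigma_2)$, where $\sigma_1$ extends $\rho$ over $\pi(D)$ and $\sigma_2\colon\pi(T)\to\Omega$ sends $m$ to $\rho(\eta)$. The two can be chosen independently. Likewise, a cocycle that vanishes on the peripheral image is a pair consisting of a $\sigma_1$-cocycle that vanishes on $\operatorname{im}\iota_D$ and a $\sigma_2$-cocycle that vanishes on $m$. Dimensions add, and taking suprema gives the first formula. The second is the same calculation with $\eta=\mu$.
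\end{proof}

\begin{lemma}\label{lem:Positive}
Let $\pi$ be a countable group and let $\omega\in\pi$ be nontrivial. There are a countable group $\Omega\supset\pi$ and a $2$-knot $T$ with $b_T(\omega)>0$.
\end{lemma}

\begin{proof}
First suppose that $\omega$ has finite order. Embed $\langle\omega\rangle$ in a finite nonabelian simple group $B$, and set $\Omega:=\pi*_{\langle\omega\rangle}B$. A finitely generated group that is normally generated by one element is a quotient of a classical knot group, with a meridian mapping to that element \cite{Joh}. Spinning such a knot gives a $2$-knot $T$ and an epimorphism $\sigma\colon\pi(T)\to B$ with $\sigma(m)=\omega$. Let $v\in\ell^2\Omega$ be the characteristic function of $\langle\omega\rangle$. The cocycle $g\mapsto\sigma(g)v-v$ vanishes on $m$, and it is nonzero because $B\neq\langle\omega\rangle$.

Now suppose that $\omega$ has infinite order. Let $T_0$ be the $2$-twist spun trefoil. Its group is $\Z\ltimes\Z/3$ \cite{Zee}, so it contains an element $a$ of order three. Amalgamate $\pi$ with $\pi(T_0)$ by identifying $\omega$ with a meridian of $T_0$, and apply the first case to this amalgam and to $a$. We obtain a group $\Omega$, a $2$-knot $T_1$, a homomorphism $\sigma_1\colon\pi(T_1)\to\Omega$ that sends a meridian to $a$, and a nonzero $\sigma_1$-cocycle $c$ that vanishes on this meridian.

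Set $T:=T_0(a,T_1)$. By \eqref{eq:Pushout}, the inclusion $\pi(T_0)\subset\Omega$ and $\sigma_1$ combine to give a homomorphism $\sigma\colon\pi(T)\to\Omega$ that sends the meridian of $T$ to $\omega$. The zero cocycle on $\pi(T_0)$ and $c$ combine to give a nonzero $\sigma$-cocycle that vanishes on that meridian.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Char}]
Assume (1), and let $D'$ have the same kernel as $D$. By Theorem~\ref{thm:Main}, we can write $D=D_K\#S$ and $D'=D_K\#S'$. Then $D\#S'=D'\#S$, which proves (2). Clearly (2) implies (3).

Suppose that (1) fails. Choose $\eta$ in the commutator subgroup of $\pi(K)$ with $\omega:=\iota_D(\eta)\ne1$. Let $\Omega\supset\pi(D)$ and $T$ be given by Lemma~\ref{lem:Positive}. Define
\[
D_0:=D\qquad\text{and}\qquad D_{n+1}:=D_n(\iota_{D_n}(\eta),T).
\]
All these discs have the same kernel.

Let $\rho\colon\pi(K)\to\Omega$ be $\iota_D$ followed by the inclusion. Let $\rho_0\colon\pi(K)\to\Omega$ be the homomorphism with cyclic image such that $\rho_0(\mu)=\rho(\mu)$. Both extend over the group of every $D_n\#S$. For a disc $D'$ over whose group they extend, set
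\[
\delta(D'):=b_{D'}(\rho)-b_{D'}(\rho_0).
\]
This depends only on the map $\iota_{D'}$ up to isomorphism, so it is invariant under ambient isotopy rel.\ boundary. By Lemma~\ref{lem:Additive} it is also unchanged by connected sum with a $2$-knot. Since $\rho_0(\eta)=1$ and $b_T(1)=0$, the same lemma gives
\[
\delta(D_n)=\delta(D)+n\,b_T(\omega).
\]
As $b_T(\omega)>0$, no two of the $D_n$ agree modulo local knotting. So (3) fails.
\end{proof}

\section{Slice discs with group $G$.}\label{sec:G}

The next lemma is a variant of the asphericity argument in \cite[Lemma 2.1]{CP}.

\begin{lemma}\label{lem:Dichotomy}
A slice disc with group $G$ is either peripherally cyclic or homotopy ribbon.
\end{lemma}

\begin{proof}
Write $N$ for the exterior and $H\le G$ for the peripheral image, which is also the image of $\pi_1(\partial N)$. A meridian $\mu$ generates the abelianisation, so $G=\langle\mu\rangle\ltimes\Z[\frac12]$, where $\mu$ acts by $2^{\pm1}$. Since $\mu\in H$, the subgroup $H\cap\Z[\frac12]$ is an ideal. If it is zero, then $H$ is cyclic. Otherwise $H$ has finite index $k$ in $G$, and we must show that $k=1$.

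Use $\Z[G]$ coefficients. We have $H_0(N,\partial N)=0$, and
\[
\mathcal I:=H_1(N,\partial N)=\ker(\Z[G/H]\to\Z)
\]
is free abelian of rank $k-1$. The module $\Hom_\Z(\mathcal I,\Z[G])$ is therefore free of rank $k-1$. As $G$ has one end,
\[
\Ext^i_{\Z[G]}(\mathcal I,\Z[G])\cong H^i(G;\Z[G])^{k-1}=0\qquad\text{for }i=0,1.
\]
Since $N$ is a homology circle and $G$ is poly-(torsion-free abelian), $N$ is acyclic over the Ore field of $\Z[G]$ \cite[Proposition 2.10]{COT}. By duality so is $(N,\partial N)$. Hence $H_2(N,\partial N)$ is torsion, and admits no nonzero homomorphism to $\Z[G]$.

The universal coefficient spectral sequence now gives $H^i(N,\partial N)=0$ for $i\le2$. By duality $H_i(N)=0$ for $i\ge2$, so $N$ is aspherical. Since $G$ has cohomological dimension two, duality yields $\mathcal I\cong H^3(N;\Z[G])=0$. Thus $k=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:G}]
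If $\Delta_K$ is nontrivial, then $K$ has no peripherally cyclic disc, and Lemma~\ref{lem:Dichotomy} gives (2).

If $\Delta_K\doteq1$, then by Corollary~\ref{cor:Fixed} it remains to count the oriented $2$-knots with group $G$. Hillman \cite{Hil} proved that $F$ is the only one, up to equivalence and changes of orientation. Since $F$ is ribbon, it is the double of a disc, and so it is unchanged when the orientations of both $S^4$ and $S^2$ are reversed. This leaves $F$ and $F^r$. They are distinct, because one has Alexander module $\LZ/(t-2)$ and the other $\LZ/(2t-1)$.
\end{proof}

\section{Examples}\label{sec:Examples}

\begin{example}
The group of a fibred knot is free-by-cyclic, so it has no nontrivial perfect subgroup and Corollary~\ref{cor:Fixed} applies. For instance, if $\Delta_K\doteq1$, then every slice disc for $K$ whose group is the trefoil group has the form $D_K\#S$ for a unique $S$. There are infinitely many such $2$-knots $S$ \cite{Suc}. The trefoil group contains a nonabelian free group.
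\end{example}

\begin{example}
Let $K$ be obtained from $9_{46}$ by tying two Alexander polynomial one knots into its bands, as in \cite[Section 6]{CP}. Let $\pi$ be any group with no nontrivial perfect subgroup. Two applications of Theorem~\ref{thm:Satellite} identify the slice discs for $K$ with group $\pi$ with those for $9_{46}$, and homotopy ribbon discs correspond to homotopy ribbon discs.
\end{example}

\begin{example}
Let $N$ be a connected $4$-manifold whose boundary $Y$ is a homology sphere, and suppose that $\pi_1(Y)\to\pi_1(N)$ is trivial. Let $V$ be the contractible manifold bounded by $Y$ \cite[Corollary 9.3C]{FQ}, and let $Z$ be $V$ with an open ball removed. Theorem~\ref{thm:Absorb} applies with $Q=Z\times I$ and $E=V\#-V$. It shows that $N$ is homeomorphic rel.\ boundary to $V\#(N\cup_Y-V)$, whatever $\pi_1(N)$ may be.
\end{example}

\section{Isotopies that move the boundary}\label{sec:Relax}

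Allowing the boundary to move can identify distinct slice discs, as it does for the two homotopy ribbon discs for $9_{46}$ with group $G$ \cite[Section 6]{CP}. This does not happen for the discs classified here.

\begin{proposition}
Let $D$ and $D'$ be peripherally cyclic slice discs for $K$. If an orientation preserving homeomorphism $h$ of $D^4$ carries $D$ to $D'$ as oriented discs, then $D$ and $D'$ are ambiently isotopic rel.\ boundary.
\end{proposition}

\begin{proof}
The double of $h$ carries $D\cup-D_K$ to $D'\cup-h(D_K)$. The disc $h(D_K)$ is a slice disc for $K$ with group $\Z$, so it is ambiently isotopic to $D_K$ rel.\ boundary. Hence $D\cup-D_K$ and $D'\cup-D_K$ are equivalent $2$-knots, and the result follows from Theorem~\ref{thm:Main}.
\end{proof}

\end{document}
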